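\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newdefinition{defn}[thm]{Definition}
\newdefinition{exmp}[thm]{Example}
\newdefinition{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\begin{frontmatter}

\title{The conductor of the generic matrix algebra\\ and swap polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine the order of growth of the least degree in which the
  algebra of generic $n\times n$ matrices shares a nonzero ideal with
  its trace ring. The known elements of this conductor have degree
  quadratic in $n$. We construct a multilinear polynomial of degree
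  $4n-2$ with integer coefficients whose value is multiplied by
  $\det V$ when $n$ of its arguments are multiplied by a matrix $V$.
  It follows that, in characteristic different from $2$, the least
  degree of the conductor lies between $2n-2$ and $4n-3$. As an
  application, we show that the least degree of a swap polynomial,
  balanced or not, is also linear in $n$. More generally, we find up
  to a factor $8$ the least degree of a tensor polynomial which acts
  on tensor space as a nonzero multiple of a given permutation.
\end{abstract}

\end{frontmatter}

\section*{Introduction}
The \emph{conductor} of a ring extension $R\subseteq T$ is the largest
ideal of $T$ contained in $R$. A basic instance in the theory of
polynomial identities is the algebra $R$ of generic $n\times n$
matrices inside its \emph{trace ring} $T$, obtained by adjoining the
coefficients of characteristic polynomials. The ring $T$ is accessible
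through invariant theory \cite{procesi76,razmyslov74}, and the
conductor is the means of carrying information back to $R$. The
classical source of elements of the conductor goes back to Razmyslov
\cite{razmyslov73}, see also \cite{drenskyformanek}. If a multilinear
polynomial alternates in $n^2$ of its arguments, then multiplying
these arguments by a matrix $V$ multiplies its value by $(\det V)^n$.
Such a polynomial has degree at least $n^2$, while the elementary
lower bound for the degree of an element of the conductor is only
linear in $n$.

In this paper we show that the linear bound gives the true order of
growth. We define a multilinear polynomial $f_n$ of degree $4n-2$ such
that
\[
f_n(x;Vy_1,\ldots,Vy_n;z)=\det(V)\,f_n(x;y_1,\ldots,y_n;z)
\]
for $n\times n$ matrices over any commutative ring. Over an infinite
field of characteristic different from $2$ its trace $c$ is nonzero,
and the product of $c$ with an arbitrary element of $T$, however many
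traces that element involves, is an ordinary noncommutative
polynomial. We deduce that the least degree of the conductor is at
least $2n-2$ and at most $4n-3$. For a fixed number $d\geq2$ of
generic matrices we obtain elements of degree $O(n\log n)$.

Our application concerns \emph{swap polynomials}. These are tensor
polynomials $\sum a_i\otimes b_i$ whose values on $n\times n$ matrices
are scalar multiples, not all zero, of the flip of the two tensor
factors. Trillo, Dive and Navascu\'es \cite{tdn} proved their
existence and used them to transfer evolution time between
uncontrolled quantum systems. For this purpose the polynomial has to
be \emph{balanced}, that is, homogeneous of the same degree in both
factors. Procesi \cite{procesiswap} gave several further
constructions. In all of these the degree grows at least
quadratically. We obtain a swap polynomial of degree $4n-2$ and a
balanced one of degree $8n-4$ in each factor, and we show that no swap
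polynomial has degree below $2n-1$. If a permutation $\pi$ of $k$
tensor factors is a product of $\ell$ transpositions and no fewer,
then the least degree needed to realize $\pi$ in this way lies between
$n\ell/2$ and $(4n-2)\ell$.

The closest earlier work on low degrees deals with central
polynomials. Formanek \cite{formanek72} found one of degree $n^2$,
Halpin \cite{halpin} found weak identities of degree about $n^2/2$,
and Drensky \cite{drensky95} found central polynomials of degree
$(n-1)^2+4$ in characteristic zero. See \cite{drenskykostadinov} for a
recent account. An element of the conductor of degree $m$ yields a
central polynomial of degree $m+1$, so these results also indicate how
far the conductor had been reached. The invariant $c$ is in particular
a central polynomial. The property established here is stronger,
since one and the same $c$ absorbs all products of traces, and we use
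this to balance swap polynomials at linear cost.

The proof uses matrices with anticommuting entries, as in Rosset's
proof \cite{rosset} of the Amitsur--Levitzki theorem, together with
the determinant identity underlying the Berezinian \cite{berezin}. We
expand one inverse determinant in two ways. One expansion gives the
trace of a noncommutative polynomial, and the other exhibits the
factor $\det V$. The passage between traces and polynomials is the
transform introduced by Razmyslov \cite{razmyslov73}. We do not
determine the best constants, and the construction degenerates in
characteristic $2$.

\section{Generic matrices and tensor polynomials}\label{section:generic}
We fix an integer $n\geq2$ and an infinite field $K$. Matrix units are
denoted by $e_{ij}$. For an $n\times n$ matrix $A$ over a commutative
ring, $\sigma_k(A)$ is defined by $\det(1+sA)=\sum_k\sigma_k(A)s^k$,
and $\adj A$ is the adjugate of $A$.

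Let $X_1,X_2,\ldots$ be $n\times n$ matrices whose entries are
independent commuting indeterminates over $K$. We identify a
polynomial in these indeterminates with the corresponding scalar
matrix. Degrees are taken with respect to these indeterminates. The
symbol $X_0$ stands for any one of the $X_i$ which does not occur in
the other expressions under discussion.

\begin{defn}
  Let $R$ be the unital $K$-algebra generated by the $X_i$. Let $C$ be
  the commutative $K$-algebra generated by all $\sigma_k(w)$, where
  $w$ is a monomial in the $X_i$. The \emph{trace ring} is $T=CR$, and
  the \emph{conductor} is
  \[
  \mathfrak c=\{g\in T\mid gT\subseteq R\}=\{g\in T\mid gC\subseteq R\}.
  \]
  We write $R_d$ and $T_d$ for the algebras defined in the same way
  from $X_1,\ldots,X_d$.
\end{defn}

All these algebras are graded by the degree in each $X_i$, and
$\mathfrak c$ is a graded ideal of both $R$ and $T$. The next two
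lemmas are standard, see \cite{drenskyformanek}. The first one is the
form of Razmyslov's transform that we need.

\begin{lem}\label{lem:transform}
  Let $g\in T$. If $\tr(X_0g)\in\tr(R)$, then $g\in R$.
\end{lem}
\begin{proof}
  Write $\tr(X_0g)=\tr(h)$ with $h\in R$. Passing to the component of
  degree one in $X_0$, we may assume that $h=\sum_ia_iX_0b_i$, where
  $a_i,b_i\in R$ do not involve $X_0$. Comparing the coefficients of
  the entries of $X_0$ gives $g=\sum_ib_ia_i$.
\end{proof}

\begin{lem}\label{lem:staircase}
  A nonzero noncommutative polynomial which vanishes on all upper
  triangular $k\times k$ matrices over $K$ has degree at least $2k$.
\end{lem}
\begin{proof}
  Linearization does not raise the degree, so we may assume that the
  polynomial is multilinear of degree $m$ and contains the monomial
  $x_1\cdots x_m$. If $m<2k$, substitute the first $m$ terms of
  $e_{11},e_{12},e_{22},e_{23},\ldots,e_{kk}$. This monomial is then
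  the only one with a nonzero value.
\end{proof}

Let $K\langle x\rangle$ be the free unital algebra on
$x_1,x_2,\ldots$. A \emph{tensor polynomial} is an element of
$K\langle x\rangle^{\otimes k}$. Its \emph{value} is the
$n^k\times n^k$ matrix obtained by substituting $X_i$ for $x_i$ in
every factor and taking Kronecker products. For
$\pi\in\mathfrak S_k$ let $P_\pi$ be the operator on
$(K^n)^{\otimes k}$ which moves the factor in place $p$ to place
$\pi(p)$.

\begin{defn}
  A \emph{$\pi$-polynomial} is a tensor polynomial, homogeneous for
  the total degree, whose value is $\gamma P_\pi$ for a nonzero scalar
  polynomial $\gamma$. It is \emph{balanced} if it is homogeneous of
  one and the same degree in each of the $k$ factors. For $k=2$ and
  $\pi=(1\,2)$ we speak of a \emph{swap polynomial}.
\end{defn}

The map sending $a\otimes b$ to the operator $X\mapsto aXb$ is
bijective, and it sends $P_{(1\,2)}=\sum_{i,j}e_{ij}\otimes e_{ji}$ to
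$X\mapsto\tr(X)$. Hence for $a_i,b_i\in R$ and scalar $\gamma$ we have
\begin{equation}\label{equation:swap}
  \sum_ia_i\otimes b_i=\gamma P_{(1\,2)}
  \quad\Longleftrightarrow\quad
  \sum_ia_iX_0b_i=\gamma\tr(X_0).
\end{equation}
Let $\ell(\pi)$ be $k$ minus the number of cycles of $\pi$. This is
the least number of transpositions with product $\pi$. We record the
lower bounds first. They hold in every characteristic.

\begin{prop}\label{prop:lower}
  \begin{enumerate}
  \item A nonzero homogeneous element of $\mathfrak c$ has degree at
    least $2n-2$.
  \item A swap polynomial has degree at least $2n-1$.
  \item A $\pi$-polynomial has degree at least $n\ell(\pi)/2$.
  \end{enumerate}
\end{prop}
\begin{proof}
  1. Let $g\in\mathfrak c$ be nonzero and homogeneous of degree $m$.
  Then $g\tr(X_0)$ is a linear combination of monomials of degree one
  in $X_0$ and degree $m$ in the other matrices. As $\tr(X_0)$ is not
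  a multiple of $X_0$, we have $m\geq1$. Put $X_0=e_{nn}$, and for the
  other $X_i$ take matrices with zero last row and column. All the
  monomials then vanish, whereas $\tr(X_0)=1$. So a homogeneous
  polynomial representing $g$ vanishes on $M_{n-1}(K)$, and
  Lemma~\ref{lem:staircase} gives $m\geq2n-2$.

  2. A swap polynomial of degree $m$ gives, by \eqref{equation:swap},
  a nonzero polynomial $h$ of degree $m+1$ with value
  $\gamma\tr(X_0)$. Take the $X_i$ upper triangular and $X_0=e_{nn}$.
  The $(1,1)$ entry of $h$ is then zero, so $\gamma$ vanishes on upper
  triangular matrices. Therefore $h$ does too, and $m+1\geq2n$.

  3. Choosing every second element along each cycle of $\pi$, we find
  a set $A\subseteq\{1,\ldots,k\}$ with $\pi(A)\cap A=\emptyset$ which
  contains $\lfloor l/2\rfloor$ elements of each cycle of length $l$.
  Thus $|A|\geq\ell(\pi)/2$. Fix $v\in\{1,\ldots,n\}$, choose $u\neq v$,
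  and let $\mathfrak p_v$ be the ideal of the polynomial ring
  generated by the off-diagonal entries in row $v$ of all the $X_i$.
  The $(v,u)$ entry of any element of $R$ lies in $\mathfrak p_v$.

  Consider the entry of $\gamma P_\pi$ whose column multi index is $v$
  on $A$ and $u$ elsewhere, and whose row multi index is $v$ on
  $\pi(A)$ and $u$ elsewhere. It equals $\gamma$. Computed from the
  tensor polynomial, it is a sum of products which contain a $(v,u)$
  entry for each place in $\pi(A)$. Hence
  $\gamma\in\mathfrak p_v^{|A|}$. So each monomial of $\gamma$ has
  degree at least $|A|$ in the indeterminates of row $v$. This holds
  for all $v$, and thus $\deg\gamma\geq n|A|$.
\end{proof}

\section{Odd matrices}\label{section:odd}
In this section $\Lambda=\Lambda_0\oplus\Lambda_1$ is a Grassmann
algebra with finitely many generators over a commutative
$\mathbb Q$-algebra. An $n\times n$ matrix is called \emph{even} if
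its entries lie in $\Lambda_0$ and \emph{odd} if they lie in
$\Lambda_1$. Since $\Lambda_0$ is commutative, even matrices have
determinants and adjugates with the usual properties. Central
indeterminates $s,t$ are adjoined to the base ring when needed.

If $\alpha$ and $\beta$ are odd, then $\alpha\beta$ is even and its
entries lie in a nilpotent ideal. In particular $1-\alpha\beta$ is
invertible. The following facts are classical
(\cite{berezin,rosset}).

\begin{lem}\label{lem:odd}
  Let $\alpha,\beta,\psi$ be odd matrices.
  \begin{enumerate}
  \item $\det(1-\alpha\beta)\det(1-\beta\alpha)=1$.
  \item $\det(1-t\psi^2)=1$ and
    $\adj(\psi^2)=(-1)^{n-1}\psi^{2n-2}$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Moving an odd factor from one end of a trace to the other, past an
  odd matrix, changes the sign. So
  $\tr((\alpha\beta)^k)=-\tr((\beta\alpha)^k)$ for $k\geq1$. The first
  claim follows from $\det(1-A)=\exp(-\sum_{k\geq1}\tr(A^k)/k)$, where
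  all series are finite in our situation.

  For $\alpha=\beta=\psi$ we get $\tr(\psi^{2k})=0$, hence
  $\sigma_k(\psi^2)=0$, for all $k\geq1$. The second claim now follows
  from
  $\adj A=\sum_{k=0}^{n-1}(-1)^{n-1-k}\sigma_k(A)A^{n-1-k}$.
\end{proof}

We write $[t^k]$ for the operation of taking the coefficient of $t^k$.
A coefficient of an inverse determinant is in general a sum of
products of many traces. The next lemma singles out one which is a
single trace.

\begin{lem}\label{lem:coefficient}
  Let $U$ and $W$ be invertible even matrices and let $\varphi$ be
  odd. Then
  \[
  [t^{n-1}]\;\frac{\det W}{\det(U-t\varphi W^{-1}\varphi)}
  =\tr\bigl(W\,(U^{-1}\varphi)^{2n-2}\,U^{-1}\bigr).
  \]
\end{lem}
\begin{proof}
  Put $\psi=U^{-1}\varphi$. By the first part of Lemma~\ref{lem:odd},
  applied to $t\psi$ and $W^{-1}\varphi$,
  \[
  \frac{\det W}{\det(U-t\varphi W^{-1}\varphi)}
  =\frac{\det W}{\det U}\,\det(1-tW^{-1}\varphi\psi)
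  =\det(U^{-1}W-t\psi^2).
  \]
  For even matrices $A$ and $B$ one has
  $[t^{n-1}]\det(A-tB)=(-1)^{n-1}\tr(A\adj B)$. By the second part of
  Lemma~\ref{lem:odd}, the coefficient in question is therefore
  $\tr(U^{-1}W\psi^{2n-2})$.
\end{proof}

\section{A determinant identity and its multilinear version}
\label{section:identity}

\begin{defn}
  For odd matrices $\alpha,\beta,\varphi$ let
  \[
  F(\alpha,\beta,\varphi)=
  \sum_{\substack{j_0,\ldots,j_{2n-2}\geq0\\ j_0+\cdots+j_{2n-2}=n}}
  (\alpha\beta)^{j_0}\,\varphi\,(\alpha\beta)^{j_1}\,\varphi\cdots
  \varphi\,(\alpha\beta)^{j_{2n-2}}.
  \]
  This is the sum of all products of $n$ factors $\alpha\beta$ and
  $2n-2$ factors $\varphi$.
\end{defn}

\begin{prop}\label{prop:F}
  Let $\alpha,\beta,\varphi$ be odd and let $V$ be even. Then
  \begin{align}
    F(\alpha,V\beta,\varphi)&=\det(V)\,F(\alpha,\beta,\varphi),
    \label{equation:F}\\
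    \tr F(\alpha,\beta,\varphi)&=
    (-1)^n\,[t^{n-1}]\det\bigl(\beta(1-t\varphi^2)^{-1}\alpha\bigr).
    \label{equation:trF}
  \end{align}
\end{prop}
\begin{proof}
  Let $W\in\mathrm{GL}_n(\mathbb Q)$ and consider the polynomial
  \[
  B(s,t)=\frac{\det W}{\det(1-s\alpha V\beta-t\varphi W^{-1}\varphi)}.
  \]
  Apply Lemma~\ref{lem:coefficient} with $U=1-s\alpha V\beta$, and
  expand each of the $2n-1$ factors $U^{-1}$ as a geometric series.
  This gives
  \[
  [s^nt^{n-1}]\,B=\tr\bigl(W\,F(\alpha,V\beta,\varphi)\bigr).
  \]
  Now put $Y=1-t\varphi W^{-1}\varphi$. The first part of
  Lemma~\ref{lem:odd}, applied to $sY^{-1}\alpha$ and $V\beta$, gives
  \[
  B=\frac{\det W}{\det Y}\,\det(1-sV\beta Y^{-1}\alpha).
  \]
  Both $V$ and $\beta Y^{-1}\alpha$ are even $n\times n$ matrices.
  Hence the coefficient of $s^n$ in the last determinant is
  $(-1)^n\det(V)\det(\beta Y^{-1}\alpha)$. Comparing the two
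  expansions, we obtain
  \[
  \tr\bigl(W\,F(\alpha,V\beta,\varphi)\bigr)=\det(V)\cdot
  (-1)^n[t^{n-1}]\,\frac{\det W\,\det(\beta Y^{-1}\alpha)}{\det Y}.
  \]
  The expression following $\det(V)$ does not depend on $V$, so it
  equals $\tr(WF(\alpha,\beta,\varphi))$. As the matrices $W$ span
  $M_n(\mathbb Q)$, this proves \eqref{equation:F}. For $V=W=1$ we
  have $\det Y=1$ by Lemma~\ref{lem:odd}, which proves
  \eqref{equation:trF}.
\end{proof}

Next we remove the Grassmann generators. Let
$\Sh(b_1,\ldots,b_p;z_1,\ldots,z_q)$ be the sum of the
$\binom{p+q}{p}$ products of all the $b_i$ and $z_j$ in which the
$b_i$ occur in their given order, and so do the $z_j$.

\begin{defn}
  Let $x=(x_1,\ldots,x_n)$, $y=(y_1,\ldots,y_n)$ and
  $z=(z_1,\ldots,z_{2n-2})$ be noncommuting variables. Put
  \begin{multline*}
    f_n(x;y;z)=\sum_{\mu,\nu\in\mathfrak S_n}\;
    \sum_{\rho\in\mathfrak S_{2n-2}}\sgn(\mu)\sgn(\nu)\sgn(\rho)\\
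    \cdot\Sh\bigl(x_{\mu(1)}y_{\nu(1)},\ldots,x_{\mu(n)}y_{\nu(n)};\;
    z_{\rho(1)},\ldots,z_{\rho(2n-2)}\bigr).
  \end{multline*}
  This is a multilinear polynomial of degree $4n-2$ with integer
  coefficients.
\end{defn}

Let $x_i,y_i,z_j$ be matrices over a commutative $\mathbb Q$-algebra,
take Grassmann generators $\xi_i,\eta_i,\zeta_j$, and put
\begin{equation}\label{equation:generic}
  \alpha=\sum_{i=1}^n\xi_ix_i,\qquad
  \beta=\sum_{i=1}^n\eta_iy_i,\qquad
  \varphi=\sum_{j=1}^{2n-2}\zeta_jz_j.
\end{equation}
Every nonzero term of $F(\alpha,\beta,\varphi)$ contains each
generator exactly once. The products $\xi_i\eta_j$ are central, so the
choice of a shuffle contributes no sign. Thus
\begin{equation}\label{equation:Ff}
  F(\alpha,\beta,\varphi)=
  \xi_1\eta_1\cdots\xi_n\eta_n\,\zeta_1\cdots\zeta_{2n-2}\;f_n(x;y;z).
\end{equation}

\begin{thm}\label{thm:identity}
  For $n\times n$ matrices over any commutative ring,
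  \[
  f_n(x;Vy_1,\ldots,Vy_n;z)=\det(V)\,f_n(x;y_1,\ldots,y_n;z).
  \]
\end{thm}
\begin{proof}
  Over a $\mathbb Q$-algebra this follows from \eqref{equation:F} and
  \eqref{equation:Ff}. The entries of both sides are polynomials with
  integer coefficients in the entries of the matrices, so the identity
  holds over every commutative ring.
\end{proof}

It remains to see that $f_n$ is not a polynomial identity.

\begin{prop}\label{prop:nonzero}
  Put $r(1)=1$ and $r(i)=i-1$ for $2\leq i\leq n$. For
  \[
  x_i=e_{ii},\quad y_i=e_{i,r(i)}\quad(1\leq i\leq n),\qquad
  z_{2j-1}=e_{jj},\quad z_{2j}=e_{j,j+1}\quad(1\leq j<n)
  \]
  we have $\tr f_n(x;y;z)=2^{n-1}$.
\end{prop}
\begin{proof}
  We may compute over $\mathbb Q$. Define $\alpha,\beta,\varphi$ by
  \eqref{equation:generic} and let $Z=(1-t\varphi^2)^{-1}$. The $(i,j)$
  entry of $\beta Z\alpha$ is $\eta_i\xi_jZ_{r(i),j}$. Reordering the
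  $\xi_j$ cancels the sign in the determinant, so
  \begin{equation}\label{equation:permanent}
    (-1)^n\det(\beta Z\alpha)=\xi_1\eta_1\cdots\xi_n\eta_n
    \sum_{\mu\in\mathfrak S_n}\prod_{i=1}^nZ_{r(i),\mu(i)}.
  \end{equation}
  The matrix $\varphi^2$ is strictly upper triangular. With the
  convention $\zeta_{2n-1}=0$, its $(j,j+1)$ entry is
  \[
  u_j=\zeta_{2j-1}\zeta_{2j}+\zeta_{2j}\zeta_{2j+1}.
  \]
  Hence $Z_{ab}=0$ for $a>b$. For $a\leq b$ the entry $Z_{ab}$ has
  degree at most $b-a$ in $t$, and
  $[t^{b-a}]Z_{ab}=u_a\cdots u_{b-1}$.

  So only permutations with $\mu(i)\geq r(i)$ for all $i$ contribute to
  \eqref{equation:permanent}. For $j<n$ there are $j+1$ indices $i$
  with $r(i)\leq j$. If we choose $\mu^{-1}(1),\mu^{-1}(2),\ldots$ in
  turn, we therefore have two choices at each of the first $n-1$ steps
  and one at the last. Thus there are $2^{n-1}$ such permutations.

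  Fix one of them. For $j<n$, exactly $(j+1)-j=1$ index $i$ satisfies
  $r(i)\leq j<\mu(i)$. Consequently $\sum_i(\mu(i)-r(i))=n-1$ and
  \[
  [t^{n-1}]\prod_iZ_{r(i),\mu(i)}=u_1\cdots u_{n-1}.
  \]
  Descending induction on $j$ gives
  $u_j\cdots u_{n-1}=\zeta_{2j-1}\zeta_{2j}\cdots\zeta_{2n-2}$. The
  claim now follows from \eqref{equation:trF} and \eqref{equation:Ff}.
\end{proof}

\begin{exmp}
  Let $n=2$. In Proposition~\ref{prop:nonzero} we have $x_1y_2=0$, so
  the two blocks are $a=x_1y_1=e_{11}$ and $b=x_2y_2=e_{21}$. The value
  of $f_2$ is the sum of all orderings of $a,b,z_1,z_2$, with a minus
  sign when $z_2$ precedes $z_1$. The orderings with nonzero trace are
  the rotations of $z_2baz_1$ and of $z_2bz_1a$. The former contribute
  $-1+1+1+1$ and the latter $-1+1+1-1$. The trace is $2$, as stated.
\end{exmp}

\section{The conductor}\label{section:conductor}
From here on we assume that $K$ has characteristic different from $2$.
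Put $D=4n-2$ and
\[
c=\tr f_n(X_1,\ldots,X_D)\in C.
\]
By Proposition~\ref{prop:nonzero}, $c$ is a nonzero multilinear
invariant of degree $D$. We can now prove the main result.

\begin{thm}[least degree of the conductor]\label{thm:conductor}
  We have $cT\subseteq R$. Moreover, the least degree $\kappa(n)$ of a
  nonzero homogeneous element of $\mathfrak c$ satisfies
  \[
  2n-2\leq\kappa(n)\leq4n-3.
  \]
\end{thm}
\begin{proof}
  Let $I\subseteq R$ be the linear span of the values of $f_n$ on
  elements of $R$. Apply Theorem~\ref{thm:identity} with $V=1+sw$,
  where $w\in R$, and take the coefficient of $s^k$. We find that
  $\sigma_k(w)f_n(x;y;z)$ is the sum of the $\binom nk$ values of $f_n$
  obtained by replacing $y_i$ with $wy_i$ for $k$ of the indices $i$.
  Hence $CI\subseteq I$, and so
  \begin{equation}\label{equation:ideal}
    C\cdot\tr(I)\subseteq\tr(I)\subseteq\tr(R).
  \end{equation}
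  Let $\gamma\in C$. Since $c\in\tr(I)$, we have
  $\tr(X_0\,c\gamma)=c\gamma\tr(X_0)\in\tr(R)$.
  Lemma~\ref{lem:transform} shows that the scalar matrix $c\gamma$
  lies in $R$. Thus $cC\subseteq R$ and $cT\subseteq R$.

  By rotating monomials under the trace, we can write $c=\tr(X_1g)$,
  where $g\in R$ is multilinear in $X_2,\ldots,X_D$. Then $g$ is
  nonzero of degree $4n-3$. We have
  $\tr(X_0g)=\tr f_n(X_0,X_2,\ldots,X_D)\in\tr(I)$, so
  $\tr(X_0\,g\gamma)\in\tr(R)$ for $\gamma\in C$ by
  \eqref{equation:ideal}. Another application of
  Lemma~\ref{lem:transform} gives $g\gamma\in R$. Hence
  $g\in\mathfrak c$ and $\kappa(n)\leq4n-3$. The lower bound is the
  first part of Proposition~\ref{prop:lower}.
\end{proof}

For finitely many matrices we use a theorem of Klep and \v Spenko
\cite{klepspenko}: if $d\geq2$ and $d^{\,l}\geq n$, then the words of
length $2l$ in a generic $d$-tuple of $n\times n$ matrices span the
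full matrix algebra.

\begin{cor}
  For $d\geq2$ there is a nonzero homogeneous scalar $c_d\in R_d$ of
  degree $(8n-4)\lceil\log_dn\rceil$ with $c_dT_d\subseteq R_d$.
\end{cor}
\begin{proof}
  As $c$ is nonzero and multilinear, the theorem just quoted provides
  words $w_1,\ldots,w_D$ of length $2\lceil\log_dn\rceil$ in
  $X_1,\ldots,X_d$ such that $c_d=c(w_1,\ldots,w_D)$ is nonzero. For
  $h\in T_d$, Theorem~\ref{thm:conductor} shows, after renaming the
  matrices, that $c(X_{d+1},\ldots,X_{d+D})h$ is a noncommutative
  polynomial in $X_1,\ldots,X_{d+D}$. Now substitute $w_i$ for
  $X_{d+i}$.
\end{proof}

We turn to tensor polynomials.

\begin{cor}\label{cor:swap}
  \begin{enumerate}
  \item The least degree of a swap polynomial lies between $2n-1$ and
    $4n-2$.
  \item There is a balanced swap polynomial of degree $8n-4$ in each
    factor.
  \item For every $k$ and every $\pi\in\mathfrak S_k$, the least degree
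    of a $\pi$-polynomial lies between $n\ell(\pi)/2$ and
    $(4n-2)\ell(\pi)$.
  \item For every $k$ and every $\pi\in\mathfrak S_k$ there is a
    balanced $\pi$-polynomial of degree $16n-8$ in each factor.
  \end{enumerate}
\end{cor}
\begin{proof}
  The lower bounds were proved in Proposition~\ref{prop:lower}.

  1. By Theorem~\ref{thm:conductor} we can write
  $c\tr(X_0)=\sum_ia_iX_0b_i$, where $a_i$ and $b_i$ are homogeneous
  polynomials of degrees $m_i$ and $D-m_i$ not involving $X_0$. By
  \eqref{equation:swap}, the tensor polynomial $\sum_ia_i\otimes b_i$
  has the value $cP_{(1\,2)}$.

  2. Let $\tau=\tr(X_1)$. For each $j\geq0$,
  Theorem~\ref{thm:conductor} provides a homogeneous polynomial
  $p_j\in K\langle x\rangle$ of degree $D+j$ with value $c\tau^j$. The
  tensor polynomial
  \[
  \sum_ia_i\,p_{D-m_i}\otimes b_i\,p_{m_i}
  \]
  has degree $2D$ in each factor, and its value is
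  $c^3\tau^DP_{(1\,2)}$.

  3. Write $\pi$ as a product of $\ell(\pi)$ transpositions. For each
  of them, put the swap polynomial of the first part in the two places
  concerned and $1$ in all others. The product of these elements of
  $K\langle x\rangle^{\otimes k}$ has the value $c^{\ell(\pi)}P_\pi$.

  4. Suppose first that $\pi^2=1$. Put the polynomial of the second
  part on each $2$-cycle of $\pi$, and put $p_D$ on each fixed point.
  This is a balanced $\pi$-polynomial of degree $2D$ in each factor.
  An arbitrary permutation is a product of two permutations of square
  $1$, and we multiply the two corresponding tensor polynomials.
\end{proof}

\begin{rem}
  The assumption on the characteristic was used only to ensure that
  $c\neq0$. It cannot be dropped for this particular $c$. Indeed,
  \eqref{equation:trF} holds over $\mathbb Z$, and in characteristic
  $2$ a Grassmann algebra is commutative. The determinant in
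  \eqref{equation:trF} then equals $\det\beta\det\alpha$, which does
  not involve $t$, so $c=0$. We do not know whether $\kappa(n)$ grows
  linearly in characteristic $2$.
\end{rem}

\end{document}
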